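\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{Q}_q}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\vep}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\title[Moment curve decoupling without the epsilon]{Decoupling for the moment curve over $\F$ without the epsilon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $q>k$ be a prime. We determine the order of magnitude of the $\ell^2L^p$ decoupling constant for the degree $k$ moment curve over $\F$ for every $p\ne k(k+1)$. At $p=k(k+1)$ we bound it by a power of a logarithm. It follows that Vinogradov's mean value theorem holds with no loss in the subcritical range, and with a polylogarithmic loss at the critical exponent, over any finite set of integers.
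\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
For $k\ge2$ and a finite set $A\subset\Z$, let $J_{s,k}(A)$ count the solutions in $A$ of
\[
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j,\qquad 1\le j\le k.
\]
Write $J_{s,k}(X)$ when $A=\{1,\dots,X\}$, and put $p_k=k(k+1)$. Wooley \cite{W16,W19} and Bourgain, Demeter, and Guth \cite{BDG} proved that $J_{s,k}(X)\lesssim_{s,\vep}X^\vep(X^s+X^{2s-p_k/2})$. The proof in \cite{BDG} goes through the decoupling inequality
\begin{equation}\label{bdg}
\D_p(\delta)\lesssim_{p,\vep}\delta^{-\vep}\big(1+\delta^{-(\frac12-\frac{p_k}{2p})}\big),
\end{equation}
whose notation is recalled below. Cook, Hughes, Li, Mudgal, Robert, and Yung \cite{CHLMRY} translated Karatsuba's classical argument into decoupling over $\F$. Their main theorem passes from an estimate at an exponent $p_0$ to one at each $p\in p_0+2k\mathbb N$. For $p\in2k\mathbb N$ it gives
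\begin{equation}\label{old}
\D_p(\delta)\lesssim_{p,\vep}\delta^{-(\frac12-\frac{p_k}{2p})-\frac{k^2}{2p}(1-\frac1k)^{p/(2k)}-\vep}.
\end{equation}
We ask how much of the factor $\delta^{-\vep}$ in \eqref{bdg} and \eqref{old} is needed.

For the parabola this is now understood. Guth, Maldague, and Wang \cite{GMW} reduced the loss to a power of $\log\delta^{-1}$. Deng, Fan, Guo, Guo, and Luo \cite{DFGGL}, and independently Li and Yung \cite{LY}, proved the sharp discrete restriction estimate. Du \cite{Du1,Du2} then proved real parabola decoupling with no loss for $p<6$ and with the sharp loss $(\log\delta^{-1})^{1/6}$ at $p=6$.

Much less is available for $k\ge3$. Schippa \cite{Sch} obtained the loss $\exp(C\log\delta^{-1}/\log\log\delta^{-1})$ for the real cubic curve. Johnsrude and Lin \cite[Appendix B]{JL} gave an effective form of \eqref{bdg} over $\F$, and remark that it yields a loss of the shape $\exp(C(\log\delta^{-1})^{1-c})$. We know of no earlier polylogarithmic bound at $p=p_k$ for any $k\geq 3$.

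\subsection*{Notation}
Constants $C,c>0$, and those implied by $\lesssim$ and $\sim$, may depend on $k$ and $q$. Other dependences are shown by subscripts. We put
\[
d=k-1,\qquad \kappa=k(k-1)/2,\qquad\text{so that}\quad p_k=2k+2\kappa .
\]
An interval has \emph{level} $j$ if its length is $q^{-j}$. We write $\delta=q^{-n}=N^{-1}$ for the smallest scale, and keep the letter $K$ for intervals of that length.

\subsection{Analysis over $\F$ and decoupling}
We use the setting of \cite{CHLMRY}. Fix a prime $q>k$ and a character $\chi$ of $\F$ with kernel $\Zq$. Haar measure gives $\Zq^k$ mass one. All functions to be decoupled are Schwartz, that is, locally constant with compact support. Let $\gamma(t)=(t,\dots,t^k)$, and let $P_\delta$ be the partition of $\Zq$ into intervals of length $\delta$. For an interval $I\subset \Zq$ and $a\in I$, put
\[
\theta_I=\Big\{\gamma(a)+\sum_{i=1}^kt_i\gamma^{(i)}(a):|t_i|\le|I|^i\Big\}.
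\]
Throughout, $f=\sum_{K\in P_\delta}f_K$ with $\widehat{f_K}$ supported in $\theta_K$, and $f_I=\sum_{K\subset I}f_K$. The decoupling constant $\D_p(\delta)$ is the best constant in
\[
\|f\|_p\le\D_p(\delta)\Big(\sum_K\|f_K\|_p^2\Big)^{1/2}.
\]

\subsection{The main result}
\begin{thm}\label{main}
Let $k\ge2$, let $q>k$ be prime, and let $\delta\in q^{-\mathbb N}$. If $2\le p<\infty$ and $p\ne p_k$, then
\[
\D_p(\delta)\sim_p1+\delta^{-(\frac12-\frac{p_k}{2p})}.
\]
At the critical exponent, $\D_{p_k}(\delta)\lesssim(\log\delta^{-1})^C$.
\end{thm}

The central step is a level set estimate in which $\delta$ does not appear.

\begin{thm}\label{level}
If $\sum_K\|f_K\|_\infty^2\le1$ and $\lambda\ge1$, then
\[
|\{|f|>\lambda\}|\lesssim\lambda^{-p_k}\log^C(2+\lambda)\,\|f\|_2^2.
\]
\end{thm}

\begin{cor}\label{cor}
Let $A\subset\Z$ be finite and nonempty, and let $(a_x)_{x\in A}$ be complex numbers. Then
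\[
\Big\|\sum_{x\in A}a_xe^{2\pi i\gamma(x)\cdot\alpha}\Big\|_{L^p([0,1]^k)}\lesssim_p\|a\|_{\ell^2}\cdot
\begin{cases}1,&2\le p<p_k,\\ \log^C(2|A|),&p=p_k.\end{cases}
\]
In particular $J_{s,k}(A)\sim_s|A|^s$ for $s<p_k/2$, and $J_{p_k/2,k}(A)\lesssim|A|^{p_k/2}\log^C(2|A|)$. The constants do not depend on $A$.
\end{cor}

For $k\ge3$ the last two statements appear to be new even when $A=\{1,\dots,X\}$. There the bound $J_{s,k}(X)\lesssim X^s$ was known to us for $s\le k+1$, see \cite{VW}. For general $A$ they give the diameter-free form of Vinogradov's mean value theorem over the integers. For the quadratic case of that problem, see \cite[Question 2.13]{BD} and \cite{Mud,CDW,LY}.

Theorem \ref{main} falls short of a full answer at the single exponent $p=p_k$, where we do not find the correct power of the logarithm. A positive power is necessary when $k=2$, by Bourgain's example \cite{B93}. When $k\ge3$ we do not know whether $\D_{p_k}(\delta)$ is bounded. We do not treat the real moment curve, and unlike \cite{CHLMRY} we do not track the dependence on $q$.

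The proof does not use \eqref{bdg} or any lower degree decoupling. It follows the high-low method and the wavepacket pruning of \cite{GMW}. The square function that retains the discarded wavepackets, and the idea of stopping when it becomes large, come from \cite{DFGGL,LY}. For the parabola, Theorem \ref{level} without the logarithm is the estimate from which Du \cite{Du1} deduces decoupling. Guth and Maldague \cite{GM} used, for the cubic curve, the fact that the high part of the square function lives on a cone. The main new ingredients are an inequality for that cone (Lemma \ref{cone}), its use through a concave potential (Proposition \ref{jump}), and an argument that removes the supercritical loss (Proposition \ref{top}).

Section \ref{basic} collects basic facts and Section \ref{sketch} outlines the argument. Section \ref{mainlemma} proves the main lemma, and Section \ref{levelproof} proves Theorem \ref{level}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{mainproof}.

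\section{Wavepackets and some basic facts}\label{basic}
Let $X$ be a polynomial of degree at most $k$ and let $I=a+q^j\Zq$. Write $X(a+q^ju)=\sum c_iu^i$ and put
\[
\|X\|_I=\max_{i\ge0}|c_i|,\qquad\osc_IX=\max_{i\ge1}|c_i|.
\]
Neither quantity depends on the choice of $a\in I$. The norm is multiplicative and dominates $|X|$ on $I$. Since $q>k$, we have $\osc_IX=|I|\,\|X'\|_I$. For $J\subset I$,
\begin{equation}\label{norms}
\|X\|_J\le\|X\|_I\le(|I|/|J|)^{\deg X}\|X\|_J,\qquad\osc_JX\le(|J|/|I|)\osc_IX.
\end{equation}

Put $\Phi_y(t)=y\cdot\gamma(t)$ for $y\in\F^k$. If $I\subset\Zq$ has level $j$, the group dual to $\theta_I$ is
\[
T_I=\{y:\osc_I\Phi_y\le1\}=\{y:\|\Phi_y'\|_I\le q^j\}.
\]
It has measure $q^{jp_k/2}$ and contains the ball $|y|\le q^j$. A function $g$ has Fourier support in $\theta_I$ exactly when
\[
g(x+y)=\chi(\Phi_y(a))g(x)\qquad(y\in T_I,\ a\in I).
\]
We then call $g$ \emph{adapted} to $I$. In this case $|g|$ is $T_I$-invariant, and $g$ is adapted to each larger interval in $\Zq$. It stays adapted to $I$ after multiplication by a $T_I$-invariant function.

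We will use the identity $\|f\|_2^2=\sum\|f_K\|_2^2$, and affine rescaling \cite[Lemma 4.1]{CHLMRY}:
\[
\|f_I\|_p\le\D_p(\delta/|I|)\Big(\sum_{K\subset I}\|f_K\|_p^2\Big)^{1/2}.
\]
Let $\E_j$ denote averaging over balls of radius $q^j$. Suppose $g_J$ is adapted to $J$ for each of the $q$ children $J$ of a level $j$ interval. Translation by $(c,0,\dots,0)$ with $|c|\le q^{j+1}$ multiplies the $g_J$ by distinct characters of $c$. Hence
\begin{equation}\label{orth}
\operatorname*{avg}_{|c|\le q^{j+1}}\Big|\sum_Jg_J(x_1+c,x_2,\dots,x_k)\Big|^2=\sum_J|g_J(x)|^2.
\end{equation}

We also need a standard martingale estimate.

\begin{lemma}\label{mart}
Let $G_0\supset G_1\supset\cdots\supset G_r$ be compact subgroups of $\F^k$. For $1\le i\le r$ let $\xi_i,\omega_i$ be real $G_i$-invariant functions with $|\xi_i|\le a$ and $\omega_i\ge0$. Suppose $t\ge0$ is such that, on each coset of $G_{i-1}$, the average of $\xi_i$ is zero and the average of $e^{t(\xi_i-\omega_i)}$ is at most one. Then for $y\ge2a$,
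\[
\Big|\Big\{\sum_i(\xi_i-\omega_i)>y\Big\}\Big|\le e^{-t(y-2a)}a^{-2}\sum_i\|\xi_i\|_2^2.
\]
\end{lemma}
\begin{proof}
By Kolmogorov's maximal inequality, the set where some partial sum exceeds $a$ has measure at most $a^{-2}\sum\|\xi_i\|_2^2$. The set where this first happens at index $i$ is $G_i$-invariant, and the partial sum is at most $2a$ there. On that set, the exponential of $t$ times the rest of the sum has average at most one. Now apply Markov's inequality.
\end{proof}

\section{Sketch of the argument}\label{sketch}
This section is only a guide. It ignores logarithms.

\subsection{Step 1: Finding a jump}
Suppose $|f(x)|>\lambda$. Follow the square function at $x$ from fine scales to coarse ones, discarding wavepackets taller than $1/\lambda$. It starts below $1$ and must at some scale become large.

\subsection{Step 2: Bounding the jump set}
An increment of the square function is a sum of terms of size at most $\lambda^{-2}$, whose absolute values add up to $O(1)$. A jump forces at least $\lambda^2$ of these terms to interfere constructively. Their phases are values of the degree $d$ polynomial $\Phi_x'$, and aligned phases determine that polynomial by Lagrange interpolation. This bounds the measure of the jump set by $\lambda^{-2\kappa}\|f\|_2^2$.

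\subsection{Step 3: Orthogonality inside the jump set}
A $k$-linear $L^2$ estimate shows that $|f|>\lambda$ on only a proportion $\lambda^{-2k}$ of the jump set. The two exponents add up to $p_k$.

\section{The main lemma}\label{mainlemma}
Let $\mathcal P$ be the space of polynomials over $\F$ of degree at most $d$, with a Haar measure. Put $\Lambda_I=\{X\in\mathcal P:\|X\|_I\le1\}$. For $J\subset I$, the group $\Lambda_I$ has index $(|I|/|J|)^\kappa$ in $\Lambda_J$.

\begin{lemma}\label{cone}
There are constants $m\in\mathbb N$ and $C_0$ with the following property. Let $\psi$ be a character of $\F$ with kernel $\Zq$. Let $F_K$, $K\in P_\delta$, be Schwartz functions on $\mathcal P$ such that
\begin{equation}\label{char}
F_K(X+Y)=\psi(Y(a))F_K(X)\quad\text{whenever }a\in K,\ \osc_KY\le1,\ |Y(a)|\le q^m.
\end{equation}
Put $F=\sum F_K$ and $S=\sum|F_K|$. If $0<\eta\le\frac12$, $\sigma=1+\kappa-\eta$ and $Q\ge C_0\log\eta^{-1}$, then
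\[
\int|F|^QS^{\sigma-Q}\lesssim\sum_K\int|F_K|^\sigma .
\]
The implied constant is independent of $\delta$, $\eta$ and $Q$. The integrand is zero where $S=0$.
\end{lemma}

\subsection{Proof of Lemma \ref{cone}}
We build a function whose integral is at most the right side, and show that it dominates the integrand on the left.

\subsubsection{The tree}
Put $\ell=d(d+2)$ and $\ell'=d(\ell+1)$. Fix a power $B\ge16$ of $q$ with $8(\ell+1)\kappa\log(2d)\le\log B$, and define $m$ by $q^m=B^{\ell'}$. We take $\vep_0>0$ small in terms of $B$, and then $C_0$ large.

Choose an interval $I_0\supset\Zq$ of length $B^g\delta$ with $g$ an integer, and put $F_K=0$ for $K\not\subset\Zq$. In this proof only, \emph{generation} $j$ consists of the subintervals of $I_0$ of length $B^{-j}|I_0|$, and each interval has $B$ children. Define $F_I$ and $S_I$ by summing over $K\subset I$, and put
\[
\cB_I=|F_I|^QS_I^{\sigma-Q}.
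\]
Then \eqref{char} holds with $I$ in place of $K$. By \eqref{norms} and \eqref{char} we have the following invariance.
\begin{itemize}
\item[($*$)] Let $A$ have generation at most $g-\ell'$, and let $J\subset A$ lie at most $\ell+1$ generations below $A$. Then $S_{A'}$ is $\Lambda_J$-invariant for every $A'\subset A$ in the tree.
\end{itemize}

The next definitions depend on a point $X\in\mathcal P$. If $S_I>0$, give a child $J$ of $I$ the weight $\pi(J)=S_J/S_I$. An interval $I$ of generation at most $g-\ell'$ is called
\begin{itemize}
\item \emph{active} if $S_I>0$ and each child has weight at most $1-\vep_0$;
\item \emph{wide} if $S_I>0$ and any $d$ children have total weight at most $1-\vep_0$;
\item \emph{quiet} if neither $I$ nor any of its $\ell$ nearest ancestors is active.
\end{itemize}
Intervals of later generations have none of these properties.

Write $\phi_I=F_I/|F_I|$ when $F_I\ne0$. Let $A$ be active, and give its descendants $A'$ that lie $\ell$ generations below it the weights $S_{A'}/S_A$. We call $A$ \emph{regular} if, for some unimodular $\phi$, those $A'$ with $F_{A'}\neq0$ and $|\phi_{A'}-\phi|<q^{-m}$ have total weight at least $1-\vep_0/8$.

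\subsubsection{Two local estimates}
\begin{lemma}\label{quiet}
Let $J$ be a child of $I$. On a coset of $\Lambda_J$ where $I$ is quiet, the ratio $\cB_I/\sum_{J'}\cB_{J'}$ has average at most one. Here $J'$ runs over the children of $I$, and $0/0=0$.
\end{lemma}
\begin{proof}
Pick $a\in J$ and $\varpi$ with $|\varpi|=|J|$. It suffices to average over the subgroup of $\Lambda_J$ formed by $y(t-a)/\varpi$, $y\in\Zq$. These translations multiply the $F_{J'}$ by distinct characters of $y$, and they fix every $S_{J'}$ and $\cB_{J'}$. We may assume that some $F_{J'}$ is nonzero.

Some child $J_*$ has weight $1-\vep$ with $\vep<\vep_0$. The case $\vep=0$ is trivial, so let $\vep>0$. Put $\alpha=|F_{J_*}|$ and $\beta=\sum_{J'\ne J_*}|F_{J'}|$, and normalize $\alpha+\beta=1$. We have $|F_I|^2\le\alpha^2+\beta^2+2\alpha\beta w$, where $w\in[-1,1]$ has mean zero. By convexity, the average of $|F_I|^Q$ is at most $\frac12(1+|\alpha-\beta|^Q)$. On the other hand, H\"older's inequality gives
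\[
S_I^{Q-\sigma}\sum_{J'}\cB_{J'}\ge\alpha^Q(1-\vep)^{\sigma-Q}+(\beta/\vep')^Q,\qquad\vep'=\vep(B/\vep)^{\sigma/Q}.
\]
If $\beta\ge\vep'$ we are done. So let $\beta<\vep'$, and note that $\vep'\le\frac14$. It is enough to show that
\begin{equation}\label{elem}
\tfrac12\big(1+(1-2\beta)^Q\big)\le(1-\beta)^Q(1-\vep)^{\sigma-Q}.
\end{equation}

If $\beta\le\vep/2$, the right side is at least one, because $Q-\sigma\ge Q/2$.

Next let $\beta>\vep/2$ and $24\sigma\log(B/\vep)\le Q$. Then $Q(\beta-\vep)\le2\sigma\vep\log(B/\vep)$, so the logarithm of the right side is at least $-6\sigma\vep\log(B/\vep)$. The logarithm of the left side is at most $-\frac14\min(1,Q\vep)$. This gives \eqref{elem} when $\vep_0$ is small.

Finally let $24\sigma\log(B/\vep)>Q$, so that $\vep<Be^{-Q/(24\sigma)}$. Put $x=\beta/\alpha\le2\vep'$. Since $Q$ is large, $Qx^2\le4Q\vep\sqrt{B\vep}\le\vep$. After division by $\alpha^Q$, the left side of \eqref{elem} is at most $\cosh(Qx)\le e^{Q\vep/2}$, and the right side is at least $e^{Q\vep/2}$.
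\end{proof}

\begin{lemma}\label{decode}
Let $J$ be a child of $I$, and let $A$ be the ancestor $d$ or $d+1$ generations above $I$. Fix a coset of $\Lambda_J$ on which $A$ is active. Let $\mathcal R$ be the union of those cosets of $\Lambda_I$ in it that contain a point where $A$ is regular. Let $\varrho$ be the density of $\mathcal R$ in the coset of $\Lambda_J$. Then $\varrho\le2/B$. If $A$ is wide, then $\varrho\le B^{-\kappa}$.
\end{lemma}
\begin{proof}
Suppose $A$ is regular at $X$ and at $X+Y$, with $Y\in\Lambda_J$. Choose a point $a'$ in each descendant $A'$ that lies $\ell$ generations below $A$. Since $\|Y\|_A\le B^\ell$, \eqref{char} gives $F_{A'}(X+Y)=\psi(Y(a'))F_{A'}(X)$. The weights of the $A'$ are the same at both points, by ($*$).

Call $A'$ good if it satisfies the condition in the definition of regularity at both points. The good $A'$ have total weight at least $1-\vep_0/4$. Their values $\psi(Y(a'))$ are $q^m$-th roots of unity at mutual distance less than $4q^{-m}$, so they are equal. Thus
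\begin{equation}\label{integral}
Y(a')-Y(a'')\in\Zq\qquad\text{for all good }A',A''.
\end{equation}

If $A$ is wide, the good intervals meet $d+1$ different children of $A$. Lagrange interpolation then gives $\osc_AY\le B^d$, and so $\osc_IY\le1$. As $Y\in\Lambda_J$, it follows that $Y\in\Lambda_I$. Hence $\mathcal R$ contains at most one coset.

In general, consider the ordered pairs $(A',A'')$ that lie in different children of $A$. They have total product weight at least $\vep_0$, so \eqref{integral} holds for at least half of them by weight. For such a pair, let $\Gamma$ be the maximum of $|Y(a')-Y(a'')|$ over $Y\in\Lambda_J$. Linear polynomials show that $\Gamma\ge B$. Expanding about a point of $J$ shows that the maximum over $\Lambda_I$ is at most $\Gamma/B$. So the cosets of $\Lambda_I$ that contain a solution of \eqref{integral} for this pair have density at most $1/B$ in $\Lambda_J$. Keeping $X$ fixed and averaging over the pairs gives $\varrho\le2/B$.
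\end{proof}

\subsubsection{The majorant}
For each child $J$ of an interval $I$ define a function $z_J\ge0$ as follows.
\begin{enumerate}[(a)]
\item Where $I$ is quiet, $z_J$ is the ratio in Lemma \ref{quiet}.
\item Where the ancestor $d$ or $d+1$ generations above $I$ is active, let $A$ be the nearer active one and put $z_J=\eta+(1-\eta)\varrho^{-1}1_{\mathcal R}$. The last term is omitted if $\mathcal R$ is empty. We say that this step \emph{belongs to} $A$.
\item Elsewhere $z_J=1$.
\end{enumerate}
The cases are exclusive, and by ($*$) the case that applies depends only on the coset of $\Lambda_J$. So $z_J$ is $\Lambda_I$-invariant and has average at most one on each coset of $\Lambda_J$.

For each $K$, let $I_0\supset I_1\supset\dots\supset I_g=K$ be its chain of ancestors, and put
\[
Z=\sum_K|F_K|^\sigma z_{I_1}\cdots z_{I_g}.
\]
Averaging each summand over $\Lambda_{I_1},\Lambda_{I_2},\dots$ in turn gives $\int Z\le\sum_K\int|F_K|^\sigma$. It remains to prove that $Z\gtrsim\cB_{I_0}$ pointwise.

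\subsubsection{A random path}
Fix $X$ with $F(X)\ne0$. Choose a random chain $I_0\supset I_1\supset\dots\supset I_g$ by moving from $I$ to a child $J$ with probability $\nu(J)$. We take $\nu(J)$ proportional to $\cB_J$ if $I$ is quiet, and to $|F_J|$ otherwise. All $F_{I_j}$ are then nonzero. Since $\cB_K=|F_K|^\sigma$, Jensen's inequality gives
\begin{equation}\label{jensen}
\log\frac Z{\cB_{I_0}}\ge\mathbf E\sum_{j<g}\Big(\log z_{I_{j+1}}+\log\frac{\cB_{I_{j+1}}}{\nu(I_{j+1})\cB_{I_j}}\Big).
\end{equation}
The $j$th summand vanishes when $I_j$ is quiet. For other $I$ put
\[
\alpha_I=\frac{|F_I|}{\sum_J|F_J|},\qquad\Delta_I=\log\frac1{\alpha_I}+\sum_J\nu(J)\log\frac{\nu(J)}{\pi(J)},\qquad H_I=\sum_J\nu(J)\log\frac1{\nu(J)}.
\]
Both terms of $\Delta_I$ are nonnegative, and we set $\Delta_I=0$ for quiet $I$. Because $\cB_J/\cB_I=(\nu(J)/\alpha_I)^Q\pi(J)^{\sigma-Q}$, the second logarithm in \eqref{jensen} has expectation, given $I_j=I$, at least
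\[
(Q-\sigma)\Delta_I-(\kappa-\eta)H_I .
\]

We must pay for the entropy terms. Always $H_I\le\log B$, so the last $\ell'$ generations cost $O(1)$. Suppose $I$ is of an earlier generation and is neither quiet nor wide. Outside some $d$ children, $\pi$ has mass less than $\vep_0$. By the variational formula for relative entropy, $\nu$ has mass at most $\Delta_I+2\vep_0$ there. Hence
\begin{equation}\label{narrowH}
\kappa H_I\le\kappa\log(2d)+\kappa(\Delta_I+2\vep_0)\log B\le\frac{\log B}{4(\ell+1)}+C\Delta_I .
\end{equation}

If $I_i$ is active, then step $j=i+d$ belongs to it. So does step $j=i+d+1$, unless $I_{i+1}$ is active. Suppose $I_i$ is regular at $X$. By Lemma \ref{decode}, each of these steps has $\log z\ge\log(B/4)\ge\frac12\log B$. If $I_i$ is also wide, each has
\[
\log z\ge\kappa\log B+\log(1-\eta)\ge(\kappa-\eta)\log B .
\]
If $I_i$ is not regular, then $\log z\ge\log\eta$, so these bounds fail by at most $C\log\eta^{-1}$.

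Leave aside these failures and the terms $C\Delta_I$. The first step that belongs to $I_i$ pays for $(\kappa-\eta)H_{I_i}$. Every remaining entropy term comes from an inactive interval at most $\ell$ generations below its nearest active ancestor $I_i$ on the path. In that case $I_{i+1}$ is inactive, and by \eqref{narrowH} the second step that belongs to $I_i$ pays for all such terms. Therefore
\begin{equation}\label{account}
\log\frac Z{\cB_{I_0}}\ge-C+(Q-C)\,\mathbf E\sum_j\Delta_{I_j}-C\log\eta^{-1}\,\mathbf E\,\#\{i:I_i\text{ active and not regular}\}.
\end{equation}

Finally, let $A$ be active of generation $i$, and let $b$ be the expectation of $\Delta_{I_i}+\dots+\Delta_{I_{i+\ell-1}}$ given $I_i=A$. None of these intervals is quiet. By the chain rule, the conditional law of $I_{i+\ell}$ has relative entropy at most $b$ with respect to the weights $S_{A'}/S_A$. At each of these steps,
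\[
\sum_J\nu(J)|\phi_J-\phi_I|^2=2(1-\alpha_I)\le2\Delta_I .
\]
So $|\phi_{I_{i+\ell}}-\phi_A|^2$ has conditional expectation at most $2\ell b$. By the inequalities of Chebyshev and Pinsker, $A$ is regular if $b$ is below a small constant. The last expectation in \eqref{account} is therefore $\lesssim\mathbf E\sum_j\Delta_{I_j}$. For large $C_0$, the right side of \eqref{account} is at least $-C$. This proves Lemma \ref{cone}.\qed

\subsection{Increments of square functions}
We will use the main lemma in the following form. Keep $m$, $\eta$ and $Q$ as above, and put $\kappa_*=\max(\kappa-1-\eta,0)$.

\begin{cor}\label{incr}
For each level $j$ interval $I\subset\Zq$, let $H_I$ be a $T_I$-invariant Schwartz function on $\F^k$. Assume it has mean zero under the translations $(c,0,\dots,0)$, $|c|\le q^{j+1}$. Put $H=\sum H_I$ and $\widetilde H_I=\E_{j+m}|H_I|$. For $L\ge1$ and $W>0$ let
\[
\Omega=\Big\{\sum_I\widetilde H_I\le L|H|,\quad W\sum_I\widetilde H_I^2\le|H|^2\Big\}.
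\]
Then $\int_\Omega|H|^2\le(CL)^QW^{-\kappa_*}\sum_I\int|H_I|^2$.
\end{cor}
\begin{proof}
Identify $x\in\F^k$ with $X=q^j\Phi_x'\in\mathcal P$. Then $T_I$ becomes $\Lambda_I$, and $H_I$ has mean zero under addition of the constants in $q^{-1}\Zq$.

Averaging over $y(t-a)/q^j$, with $a\in I$ and $y\in\Zq$, fixes $H_I$ and annihilates $H_{I'}$ for $I'\ne I$. So the $H_I$ are orthogonal, which settles the case $k=2$. Assume $k\ge3$, so that $\kappa_*=\sigma-2\geq1$.

Fourier expansion along the constants in $q^{-m}\Zq$ gives $H_I=\sum_uH_I^u$. Here $u$ runs over representatives of $(\Z/q^m\Z)^\times$, and $H_I^u$ satisfies \eqref{char} on $I$ with $\psi=\chi(u\,\cdot)$. As $H_I$ is constant on balls of radius $q^j$, we have $|H_I|,|H_I^u|\lesssim\widetilde H_I$. For $\beta\in2^\Z$ the functions $H_I^u1_{\{\widetilde H_I\le\beta\}}$ also satisfy \eqref{char}. Let $F^{\beta,u}$ and $S^{\beta,u}$ be the corresponding sums.

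At a point of $\Omega$ with $H\ne0$, choose $\beta\sim|H|/W$ so large that the terms with $\widetilde H_I>\beta$ contribute at most $|H|/2$ to $H$. For some $u$ we then have $|F^{\beta,u}|\gtrsim|H|$ and $S^{\beta,u}\lesssim L|H|$. Thus
\[
|H|^2\le(CL)^Q(W\beta)^{2-\sigma}|F^{\beta,u}|^Q(S^{\beta,u})^{\sigma-Q}.
\]
Sum over $\beta$ and $u$, integrate, and apply Lemma \ref{cone}. The result follows because $\sum_{\beta\ge\widetilde H_I}\beta^{2-\sigma}\widetilde H_I^\sigma\lesssim\widetilde H_I^2$ and $\|\widetilde H_I\|_2\le\|H_I\|_2$.
\end{proof}

\section{Proof of Theorem \ref{level}}\label{levelproof}
\subsection{The pruned square function}
From now on each interval has $q$ children. Assume $\sum_K|f_K|^2\le1$ pointwise, and let $\mu\ge e^2$. Starting from $g_K=f_K$, define
\[
g_J^-=g_J1_{\{|g_J|\le1/\mu\}},\qquad g_J^+=g_J-g_J^-,\qquad g_I=\sum_{J\text{ child of }I}g_J^- .
\]
Each $g_I$ is adapted to $I$. For $0\le j\le n$ put
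\[
M_j=\sum_{I\text{ of level }j}|g_I|^2+\sum_{J\text{ of level}>j}|g_J^+|^2 .
\]
Then
\begin{equation}\label{prune}
M_n\le1,\qquad M_j\le qM_{j+1},\qquad\Big|f-\sum_{I\text{ of level }j}g_I\Big|\le\mu M_j .
\end{equation}

\begin{prop}\label{jump}
There is a constant $C_1$ such that
\[
|\{\max_jM_j>(\log\mu)^{C_1}\}|\lesssim(\log\mu)^C\mu^{-2\kappa}\|f\|_2^2 .
\]
\end{prop}
\begin{proof}
Take $\eta=1/\log\mu$ and $Q=C_0\log\log\mu$, with $C_0$ large. A factor $C^Q$ is then a power of $\log\mu$.

\emph{A concave potential.} Put $y(u)=Q^{-1}\log_+(q^2\mu^{-2}/u)$ and define $\varphi$ by
\[
\varphi(0)=0,\qquad\varphi'(u)=\exp\Big(\frac Q2\cdot\frac{y(u)}{1+y(u)}\Big).
\]
Then $\varphi$ is concave, $1\le\varphi'\le e^{Q/2}$, and $-u\varphi''/\varphi'=\frac12(1+y)^{-2}$ for $u<q^2\mu^{-2}$. Define $\Theta_j$ like $M_j$, with each $|\cdot|^2$ replaced by $\varphi(|\cdot|^2)$. Thus $M_j\le\Theta_j\le q\Theta_{j+1}$ and $\Theta_n\le e^{Q/2}M_n$.

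For $I$ of level $j<n$, with children $J$, put
\[
u_I=\sum_J|g_J^-|^2,\qquad v_I=u_I-\max_J|g_J^-|^2,\qquad H_I=\varphi'(u_I)(|g_I|^2-u_I).
\]
We have $u_I\le q\mu^{-2}$ and $|H_I|\lesssim\varphi'(u_I)\sqrt{u_Iv_I}$. By \eqref{orth}, the $H_I$ satisfy the hypotheses of Corollary \ref{incr}. Concavity gives $\varphi(|g_I|^2)\le\varphi(u_I)+H_I$. Each term of $u_I$ other than the largest is at most $u_I/2$, so
\[
\sum_J\varphi(|g_J^-|^2)-\varphi(u_I)\ge v_I\int_{1/2}^1\big(\varphi'(ru_I/2)-\varphi'(ru_I)\big)\,dr\ge\frac{c\,\varphi'(u_I)v_I}{(1+y(u_I))^2}.
\]
Let $D_j$ be the sum of the right side over the intervals of level $j$, and let $H_j$ be the sum of their $H_I$. Since $\int H_j=0$, we obtain
\begin{equation}\label{drift}
\Theta_j-\Theta_{j+1}\le H_j-D_j,\qquad\sum_j\int D_j\le e^{Q/2}\|f\|_2^2 .
\end{equation}

Let $R_j=\max(e^{Q/2},\Theta_j,\dots,\Theta_n)$, with $R_j=e^{Q/2}$ for $j\ge n$. Put $\xi_j=H_j/R_{j+1}$ and $\omega_j=D_j/R_{j+1}$. These are constant on balls of radius $q^j$, and $\E_{j+1}\xi_j=0$. They are $O(1)$ because $\sum_I\varphi'(u_I)u_I\le\Theta_{j+1}$.

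As in the pathwise proof of Doob's inequality \cite{ABPST}, consider $\log R_j+\Theta_j/R_j$. It exceeds its value at $j+1$ by at most $(\Theta_j-\Theta_{j+1})/R_{j+1}$. Hence
\begin{equation}\label{logR}
\log R_0\le\frac Q2+1+\sum_j(\xi_j-\omega_j).
\end{equation}

\emph{Sorting the increments.} Put $\bar\xi_j^2=\E_{j+m}\xi_j^2$, $\bar\omega_j=\E_{j+m}\omega_j$ and $\bar D_j=\E_{j+m}D_j$. Say that $j$ has \emph{type} $L$ at a point if $\bar\xi_j>0$ and $L$ is the least number in $\{1,2,4,\dots\}$ with $L^2\bar\xi_j^2\ge\bar\omega_j$. Indices with no type contribute at most zero to \eqref{logR}. We claim that
\begin{equation}\label{typeL}
\sum_j\int_{\{j\text{ has type }L\}}\xi_j^2\le(CL)^{2Q}\mu^{-2\kappa}\|f\|_2^2 .
\end{equation}

At the cost of a factor $2$ we may restrict to points where $\xi_j^2\ge\bar\xi_j^2/2$. Since $R_{j+1}\sim R_{j+m}$, these points satisfy $H_j^2\gtrsim L^{-2}R_{j+m}\bar D_j$. For $i\ge1$ let $H_I^{(i)}$ be $H_I$ restricted to $\{i-1\le y(u_I)<i\}$, and let $H_j^{(i)}=\sum_IH_I^{(i)}$. Corollary \ref{incr} applies to these functions too. By Cauchy--Schwarz and the size of $u_I$,
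\[
\sum_I|H_I^{(i)}|\lesssim i\sqrt{R_{j+m}D_j},\qquad\sum_I|H_I^{(i)}|^2\lesssim i^2e^{Q/2}\mu^{-2}e^{-Q(i-1)}D_j .
\]
At each of our points, some $i$ has $|H_j^{(i)}|\ge|H_j|/(2i^2)$. Apply $\E_{j+m}$ to the last display and use $R_{j+m}\ge e^{Q/2}$. This shows that the point lies in the set $\Omega$ of Corollary \ref{incr} for the functions $H_I^{(i)}$, with $CLi^3$ in place of $L$ and with
\[
W=c\,\mu^2e^{Q(i-1)}L^{-2}i^{-6}.
\]
By that corollary and \eqref{drift}, the left side of \eqref{typeL} is at most
\[
(CL)^{2Q}\mu^{-2-2\kappa_*}\|f\|_2^2\sum_{i\ge1}(i^4e^{1-i})^Q .
\]
The sum is at most $C^Q$, and $\mu^{-2-2\kappa_*}\le e^2\mu^{-2\kappa}$. This proves \eqref{typeL}.

\emph{Summing the types.} Let $Y_{L,r}$ be the sum of $\xi_j-\omega_j$ over the $j\equiv r\pmod m$ of type $L$. For such $j$ we have $|\xi_j|\lesssim\bar\xi_j\lesssim1/L$. If $L$ exceeds a large constant $L_0$ and $t=\sqrt L$, then $\bar\xi_j^2\le4\bar\omega_j/L^2$ and
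\[
\E_{j+m}e^{t(\xi_j-\omega_j)}\le\E_{j+m}\big(1+t\xi_j+t^2\xi_j^2-c\,\omega_j\big)\le1+(4/L-c)\bar\omega_j\le1 .
\]
Apply Lemma \ref{mart} with $a=C/L$ and $y=C_2QL^{-1/4}$, where $C_2$ is large. Take $t=\sqrt L$ for $L>L_0$ and $t=0$ otherwise. With \eqref{typeL} this gives
\[
\sum_{L,r}|\{Y_{L,r}>C_2QL^{-1/4}\}|\le C^Q\mu^{-2\kappa}\|f\|_2^2 .
\]
Outside these sets \eqref{logR} yields $\log R_0\lesssim Q$. Since $\max_jM_j\le R_0$, the proposition follows.
\end{proof}

\subsection{A multilinear estimate}
The intervals in the next estimate may have any lengths and any mutual distances.

\begin{prop}\label{multi}
Let $I_1,\dots,I_k\subset\Zq$ be disjoint intervals of length at least $\delta$. Let $f_i=\sum_{K\subset I_i}f_K$, where $\sum_{K\subset I_i}|f_K|^2\le1$ for each $i$. If $\lambda$ exceeds a large constant, then
\[
\int_{\{\min_i|f_i|\ge\lambda\}}\prod_{i=1}^k|f_i|^2\lesssim(\log\lambda)^C\lambda^{-2\kappa}\sum_i\|f_i\|_2^2 .
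\]
\end{prop}
\begin{proof}
Put $\Gamma=(\log\lambda)^{C_1}$ and $\mu=\lambda/(2q\Gamma)$. Prune each $f_i$ as above, and call its square functions $M_{i,j}$.

Choose $a_i\in I_i$, put $V_i(t)=\prod_{l\ne i}(t-a_l)$, and write $|V_i(a_i)|=q^{-v_i}$. Since the intervals are disjoint,
\begin{equation}\label{V}
\|V_i\|_{I_i}=q^{-v_i},\qquad\osc_{I_i}V_i\le q^{-v_i-1},\qquad\|V_l\|_{I_i}\le q^{-v_i-1}\quad(l\ne i).
\end{equation}
For $h\in\Z$ let $G_h$ be the group of those $y$ with $\Phi_y'=\sum c_iV_i$ and all $|c_i|\le q^h$. Let $j_i(h)$ be the integer nearest to $h-v_i$ in the range from the level of $I_i$ to $n$. If $h-v_i\le n$, then \eqref{V} gives $G_h\subset T_J$ for all $J\subset I_i$ of level at least $j_i(h)$.

Let $E_h$ be the set where $h$ is the largest integer such that $M_{i,j_i(h)}>\Gamma$ for some $i$. This set is $G_h$-invariant, because an index $i$ with $j_i(h)=n$ never meets the condition. Proposition \ref{jump} gives
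\begin{equation}\label{Eh}
\sum_h|E_h|\lesssim(\log\lambda)^C\lambda^{-2\kappa}\sum_i\|f_i\|_2^2 .
\end{equation}
Off these sets, \eqref{prune} gives $|f_i|\le\sqrt\Gamma+\mu\Gamma<\lambda$. Fix $h$, and let $\tilde f_i$ be the sum of the $g_J$ over $J\subset I_i$ of level $j_i(h)$. On $E_h$ we have $M_{i,j_i(h)}\le q\Gamma$ for every $i$, and so $|f_i-\tilde f_i|\le\lambda/2$. By \eqref{Eh}, it now suffices to show that
\begin{equation}\label{klin}
\int_{E_h}\prod_i|\tilde f_i|^2\le(q\Gamma)^k|E_h| .
\end{equation}

For $l\le h$, group the terms of $\tilde f_i$ into intervals of level $j_i(l)$. Let $\Sigma_{i,l}$ be the sum of the squared moduli of the groups. Let $\Pi_l$ be the product of the $\Sigma_{i,l}$ over those $i$ with $l-v_i\le n$. We claim that the average of $\Pi_{l-1}$ over each coset of $G_l$ is at most $\Pi_l$.

A factor of $\Pi_{l-1}$ with $l-v_i=n+1$ is at most one, and we drop it. Now average in $c_1,\dots,c_k$ in turn. By \eqref{V}, translation in $c_i$ fixes the factors with other indices. It also fixes the $i$th factor if $j_i(l)=j_i(l-1)$. Otherwise, note that when $\Phi_y'=c_iV_i$, \eqref{V} and Taylor's formula give
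\[
|\Phi_y(a)-\Phi_y(a')|=|c_i|q^{-v_i}|a-a'|\qquad(a,a'\in I_i).
\]
So sibling intervals of level $j_i(l)$ carry distinct characters of $c_i$, and averaging turns $\Sigma_{i,l-1}$ into $\Sigma_{i,l}$. This proves the claim.

For very negative $l$ we have $\Pi_l=\prod|\tilde f_i|^2$, while $\Pi_h\le(q\Gamma)^k$ on $E_h$. Hence \eqref{klin} holds.
\end{proof}

\subsection{The broad-narrow argument}
We finish with a weighted form of the argument of Bourgain and Guth \cite{BG}. Put $\rho(\lambda)=\lambda^{-p_k}\log^{C_3}(2+\lambda)$, where $C_3$ is $p_k$ plus the exponent of the logarithm in Proposition \ref{multi}. For our fixed $\delta$, let $\mathcal A$ be the best constant such that
\[
|\{|f|>\lambda\}|\le\mathcal A\rho(\lambda)\|f\|_2^2
\]
under the hypotheses of Theorem \ref{level}. It is finite, by Chebyshev's inequality and the bound $|f|\le N^{1/2}$. Let $\vep$ be a small constant, chosen below. Chebyshev's inequality also lets us assume that $\lambda$ is large in terms of $\vep$.

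Put $w(I)=\sum_{K\subset I}\|f_K\|_\infty^2$, and call $I$ heavy if $w(I)>\vep$. Let $\mathcal I$ be the family of maximal intervals of length at least $\delta$ that are not heavy, omitting those with $w(I)=0$. The heavy $K$ contribute at most $\vep^{-1/2}\le\lambda/4$ to $|f|$. Put
\[
\tau=\frac{\vep\lambda}{8p_k\log\lambda},\qquad f_I^\flat=f_I1_{\{|f_I|\le\tau\}} .
\]
Where $|f|>\lambda$, one of the following holds, with $I$ running over $\mathcal I$:
\begin{enumerate}[(i)]
\item some $|f_I|$ exceeds $\lambda/(8k)$;
\item $\sum_I\min(|f_I|,\tau)^2\ge2k\tau^2$;
\item $|\sum_If_I^\flat|>\lambda/2$ and $\sum_I|f_I^\flat|^2\le2k\tau^2$.
\end{enumerate}

For (i), apply the definition of $\mathcal A$ to $f_I/\sqrt{w(I)}$. Since $\rho(b\lambda)\lesssim b^{-4}\rho(\lambda)$ for $b\ge1$, the set in (i) has measure
\[
\lesssim\mathcal A\rho(\lambda)\sum_Iw(I)\|f_I\|_2^2\le\vep\mathcal A\rho(\lambda)\|f\|_2^2 .
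\]
Fix $\vep$ so that this measure is at most $\frac12\mathcal A\rho(\lambda)\|f\|_2^2$.

In (ii), the intervals with $|f_I|<\tau\sqrt{w(I)}$ contribute at most $\tau^2$. The other terms are each at most $\tau^2$, and they sum to at least $k\tau^2$. So the sum of $\prod|f_{I_i}|^2$, over ordered $k$-tuples of distinct intervals with $|f_{I_i}|\ge\tau\sqrt{w(I_i)}$, is at least $\tau^{2k}$. Proposition \ref{multi} then bounds the measure of the set in (ii) by
\[
C(\log\tau)^C\tau^{-2k-2\kappa}\sum_{I_1,\dots,I_k}w(I_1)\cdots w(I_k)\sum_i\frac{\|f_{I_i}\|_2^2}{w(I_i)}\lesssim\rho(\lambda)\|f\|_2^2 .
\]

For (iii) we may assume that $\Zq$ is heavy, since otherwise (i) holds. Choose a point in each minimal heavy interval. There are at most $1/\vep$ such points, and the $I\in\mathcal I$ that contain one contribute at most $\tau/\vep\le\lambda/4$. Assign every other $I$ to a chosen point in its parent. For a chosen point $t_0$, sum over the $I$ of level $j+1$ assigned to it, and put
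\[
e_j=\chi(-t_0x_1)\sum_If_I^\flat,\qquad\beta_j=\sum_I|f_I^\flat|\le q\tau .
\]
These intervals are at distance $q^{-j}$ from $t_0$. So $e_j$ is invariant under translations of $x_1$ of size at most $q^j$. It has mean zero under those of size at most $q^{j+1}$, and these fix $\beta_j$.

On the set in (iii) we have $\sum\beta_j^2\le2kq\tau^2$. Also, for some $t_0$ and some $\zeta\in\{\pm1,\pm i\}$, the functions $\xi_j=\operatorname{Re}(\zeta e_j)$ have sum greater than $\vep\lambda/8=p_k\tau\log\lambda$. By Hoeffding's lemma, Lemma \ref{mart} applies with $t=1/\tau$, $\omega_j=\beta_j^2/(2\tau)$ and $a=q\tau$. It shows that the set in (iii) has measure $\lesssim\lambda^{-p_k}\|f\|_2^2$.

Altogether $\mathcal A\le\frac12\mathcal A+C$. This proves Theorem \ref{level}.\qed

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{mainproof}
\subsection{Subcritical and critical exponents}\label{interp}
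The case $p=2$ is Plancherel's theorem, so let $p>2$. Put $a_K=\|f_K\|_p$ and normalize $\sum a_K^2=1$. For $r\in\Z$ let
\[
f^{(r)}=\sum_Kf_K1_{\{2^{r-1}a_K<|f_K|\le2^ra_K\}},\qquad c_r=2^{r(p-2)}\|f^{(r)}\|_2^2 .
\]
Then $f=\sum f^{(r)}$ and $\sum c_r\le2^{p-2}$. Each $2^{-r}f^{(r)}$ satisfies the hypothesis of Theorem \ref{level}.

Suppose that $p_1<p<p_2$, and that for some $b,\mathcal C>0$ and all $r$,
\begin{equation}\label{twoexp}
\|f^{(r)}\|_{p_i}^{p_i}\le\mathcal C(2^rb)^{p_i-p}c_r\qquad(i=1,2).
\end{equation}
To bound $|\{|f|>2^lb\}|$, use $L^{p_2}$ for the terms with $r\le l$ and $L^{p_1}$ for the rest. Summing in $l$ with Young's convolution inequality gives
\begin{equation}\label{marc}
\|f\|_p^p\lesssim_p\mathcal C\sum_{i=1,2}\Big(\frac{2}{1-2^{-|1-p/p_i|}}\Big)^{p_i}.
\end{equation}

For $p<p_k$ take $p_1=2$, $p<p_2<p_k$ and $b=1$. Theorem \ref{level} gives \eqref{twoexp} with $\mathcal C\lesssim_p1$, so $\D_p(\delta)\lesssim_p1$.

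For $p=p_k$ take $p_1=2$, $p_2=p_k+1/\log N$ and $b=1$. Since $|f^{(r)}|\le2^rN^{1/2}$, Theorem \ref{level} gives \eqref{twoexp} with $\mathcal C\lesssim(\log N)^C$. The sum in \eqref{marc} is also $O((\log N)^C)$. Hence
\begin{equation}\label{crit}
\D_{p_k}(\delta)\lesssim(\log\delta^{-1})^C .
\end{equation}

\subsection{Supercritical exponents}
We show that for values of $f$ near the largest possible, only the coarsest and the finest scales cause any loss. In the next proposition and its proof, $p=p_k$.

\begin{prop}\label{top}
Let $0<\vep<1$. If $|f_K|\le1$ for all $K$, and $\lambda=N/L$ with $L\ge1$, then
\[
\lambda^p|\{|f|>\lambda\}|\lesssim_\vep L^\vep\Big(\sum_K\|f_K\|_p^2\Big)^{p/2}.
\]
\end{prop}
\begin{proof}
Let $\mathcal S$ be the least admissible constant that is at least one, for our fixed $\delta$. It is finite. The set $\{|f|>\lambda\}$ is a finite union of unit balls. Let $E$ consist of one point from each, and put $\rho=2\mathcal S(2L)^{p+\vep}$.

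\emph{Removing crowded wavepackets.} Call a coset of $T_K$ crowded if it contains more than $\rho$ points of $E$. Write $f_K=f_K'+f_K''$, where $f_K''$ is the restriction of $f_K$ to the crowded cosets. Then $\|f_K''\|_p^p\le N^{p/2}\#E/\rho$. By the definition of $\mathcal S$, we have $|f''|>\lambda/2$ at no more than half the points of $E$. So $|f'|>\lambda/2$ on at least half of $E$.

Let $r$ be the least integer with $q^r\ge64k^2L^2\rho$, and put $a=k(r+1)$. Thus $a\lesssim\log(2L\mathcal S)$. We will prove that
\begin{equation}\label{goal}
\lambda^p\#E\lesssim a^C\Big(\sum_K\|f_K\|_p^2\Big)^{p/2}.
\end{equation}
This implies $\mathcal S\lesssim_\vep\mathcal S^{1/2}$, and hence the proposition. If $2a\ge n$, then \eqref{goal} follows from \eqref{crit}. So assume $2a<n$.

\emph{Tangencies are rare.} Let $A$ have level $j$ with $a\le j<n-a$. Put
\[
T_A^+=T_A+\{(c,0,\dots,0):|c|\le q^{j+1}\}.
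\]
This group lies in $T_{A'}$ for every child $A'$ of $A$. Say that $y$ is \emph{tangent} at $A$ if $y\notin T_A^+$ but $y\in T_{A'}$ for some child $A'$. In that case
\[
\|\Phi_y'\|_{A'}\le q^{j+1}\le\osc_A\Phi_y'\le\|\Phi_y'\|_A\le q^{j+k}.
\]
It follows that $\Phi_y'$ has a root, in the algebraic closure, within distance $|A|$ of $A$. Otherwise factorization would give $\osc_A\Phi_y'<|\Phi_y'|$ throughout $A$. The intervals that are this close to a given root form a chain, along which $q^{-j}\|\Phi_y'\|_A$ strictly decreases. So each $y$ is tangent at no more than $k^2$ intervals. Moreover, let $\hat A$ be the ancestor $r$ levels above $A$. Then $\|\Phi_y'\|_{\hat A}\le q^{j+k+dr}\le q^n$, so $y\in T_K$ for all $K\subset\hat A$.

Fix $x\in E$, and let $U$ be the union of the $K$ for which $x+T_K$ is not crowded. Consider the pairs $(x',A)$ with $x'\in E$ and $x'-x$ tangent at $A$. By the last paragraph,
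\[
\sum_{(x',A)}|U\cap\hat A|\le k^2\rho .
\]
The $A$ for which $U$ has density at least $1/(8L)$ in $\hat A$ therefore have total length at most $8Lk^2\rho q^{-r}\le1/(8L)$. The union of the other $\hat A$ meets $U$ in measure at most $1/(8L)$. Hence the $K$ that lie in any of these $A$ satisfy
\begin{equation}\label{rare}
\sum_K|f_K'(x)|\le\frac N{4L}=\frac\lambda4 .
\end{equation}

\emph{The middle scales.} Let $\mathcal G_A$ be the union of the cosets $x+T_A^+$, $x\in E$, for which no $x'-x$ with $x'\in E$ is tangent at $A$. For each child $A'$, distinct cosets in $\mathcal G_A$ lie in distinct cosets of $T_{A'}$. Put $\tilde f_A=f_A'$ at level $n-a$. For $a\le j<n-a$ define recursively
\[
\tilde f_A=1_{\mathcal G_A}\sum_{A'}\tilde f_{A'} .
\]
This function is adapted to $A$. By \eqref{rare}, the sum $\tilde f$ of the $\tilde f_A$ of level $a$ has $|\tilde f|>\lambda/4$ on at least half of $E$.

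A coset of $T_A^+$ in $\mathcal G_A$ consists of $q$ cosets of $T_A$. By \eqref{orth}, the $q$ values of $|\tilde f_A|^2$ on them sum to $q\sum_{A'}|\tilde f_{A'}|^2$. So the integral of $|\tilde f_A|^p$ over this coset is at most
\[
|T_A|q^{p/2}\Big(\sum_{A'}|\tilde f_{A'}|^2\Big)^{p/2},\qquad\text{where }|T_A|q^{p/2}=|T_{A'}|.
\]
Summing over the cosets and using Minkowski's inequality gives
\[
\|\tilde f_A\|_p^2\le\sum_{A'}\|\tilde f_{A'}\|_p^2 .
\]
Iterate this from level $a$ to level $n-a$. For the first $a$ levels and the last $a$ levels use \eqref{crit} and affine rescaling. We get $\|\tilde f\|_p\lesssim a^C(\sum\|f_K\|_p^2)^{1/2}$. Since $\tilde f$ is constant on unit balls, \eqref{goal} follows.
\end{proof}

Now suppose that $\sum\|f_K\|_\infty^2\le1$ and $\lambda=N^{1/2}/L$ with $L\ge1$. The $K$ with $\|f_K\|_\infty>2LN^{-1/2}$ contribute at most $\lambda/2$ to $|f|$. Apply Proposition \ref{top} to the rest, after normalizing, with $4L^2$ in place of $L$. H\"older's inequality gives $(\sum\|f_K\|_{p_k}^2)^{p_k/2}\le\|f\|_2^2$, and so
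\[
|\{|f|>\lambda\}|\lesssim_\vep L^{2\vep}\lambda^{-p_k}\|f\|_2^2 .
\]
Integrating over $0<\lambda\le N^{1/2}$ shows that $\|f\|_{p'}^{p'}\lesssim_{p'}N^{(p'-p_k)/2}\|f\|_2^2$ for every $p'>p_k$.

Given $p>p_k$, return to the decomposition of Section \ref{interp} and choose $p_k<p_1<p<p_2$. The last estimate gives \eqref{twoexp} with $b=N^{1/2}$ and $\mathcal C\lesssim_pN^{(p-p_k)/2}$. By \eqref{marc}, $\D_p(\delta)\lesssim_pN^{\frac12-\frac{p_k}{2p}}$.

\subsection{Exponential sums and lower bounds}
After a dilation by a unit, we may assume that $\chi(u)=e^{2\pi iu}$ for $u\in\Z[1/q]$. Let $A\subset\Z$ be finite, and suppose its elements are distinct modulo $N$. The function
\[
f(y)=1_{\{|y|\le N^k\}}\sum_{x\in A}a_x\chi(\gamma(x)\cdot y)
\]
has at most one term adapted to each $K$. Its distribution on the ball $|y|\le N^k$ is that of $\sum a_xe^{2\pi i\gamma(x)\cdot\alpha}$ on the grid $\alpha\in(N^{-k}\Z/\Z)^k$.

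Take $A=\{1,\dots,N\}$ and $a_x=1$. A proportion $\gtrsim N^{-p_k/2}$ of the grid has $|\alpha_i|\le cN^{-i}$ for all $i$, in the real absolute value, and the sum is $\gtrsim N$ there. Hence $\D_p(\delta)\gtrsim_pN^{\frac12-\frac{p_k}{2p}}$. Trivially $\D_p(\delta)\ge1$. This completes the proof of Theorem \ref{main}.

For Corollary \ref{cor}, let $q$ be the least prime above $k$ and normalize $\|a\|_{\ell^2}=1$. Then $|f|\le|A|^{1/2}$. Integrating Theorem \ref{level} gives the stated moment bounds on the grid, uniformly for large $N$. Letting $N\to\infty$ gives them on $[0,1]^k$. The bounds for $J_{s,k}(A)$ follow by orthogonality, with the diagonal solutions supplying the lower bound.\qed

\begin{thebibliography}{99}
\bibitem{ABPST} B. Acciaio, M. Beiglb\"ock, F. Penkner, W. Schachermayer, and J. Temme, \emph{A trajectorial interpretation of Doob's martingale inequalities}, Ann. Appl. Probab. \textbf{23} (2013), 1494--1505.
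\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.
\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. (2) \textbf{182} (2015), 351--389.
\bibitem{BDG} J. Bourgain, C. Demeter, and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.
\bibitem{CHLMRY} B. Cook, K. Hughes, Z. K. Li, A. Mudgal, O. Robert, and P.-L. Yung, \emph{A decoupling interpretation of an old argument for Vinogradov's Mean Value Theorem}, arXiv preprint, July 2022.
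\bibitem{CDW} A. Cushman, C. Demeter, and S. Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.
\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo, and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.
\bibitem{Du1} J. Du, \emph{Parabola decoupling inequalities with constant loss}, arXiv:2612.14426.
\bibitem{Du2} J. Du, \emph{The sharp logarithmic loss in parabola decoupling}, arXiv:2612.33886.
\bibitem{GM} L. Guth and D. Maldague, \emph{Small cap decoupling for the moment curve in $\mathbb R^3$}, Anal. PDE \textbf{17} (2024).
\bibitem{GMW} L. Guth, D. Maldague, and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.
\bibitem{JL} B. Johnsrude and Z. Lin, \emph{Restricted projections and Fourier decoupling in $\mathbb Q_p^n$}, arXiv:2406.19473.
\bibitem{LY} Z. K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.
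\bibitem{Mud} A. Mudgal, \emph{Diameter-free estimates for the quadratic Vinogradov mean value theorem}, Proc. Lond. Math. Soc. \textbf{126} (2023), 76--128.
\bibitem{Sch} R. Schippa, \emph{Decoupling for complex curves and improved decoupling for the cubic moment curve}, arXiv:2302.10884.
\bibitem{VW} R. C. Vaughan and T. D. Wooley, \emph{A special case of Vinogradov's mean value theorem}, Acta Arith. \textbf{79} (1997), 193--204.
\bibitem{W16} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561.
\bibitem{W19} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. \textbf{118} (2019), 942--1016.
\end{thebibliography}
\end{document}
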